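\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{a4wide,amssymb}

\title[Embedded minimal Lagrangians.]{Embedded minimal Lagrangian submanifolds via the spherical Gauss map.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C42, 53D12}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\caJ}{\mathcal{J}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\g}[2]{\langle{#1},{#2}\rangle}
\newcommand{\e}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

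\begin{document}

\begin{abstract}
We prove that every closed connected manifold $M$ is the base of a fibre bundle, with a section, whose total space is a closed \emph{embedded} minimal Lagrangian submanifold of a complex projective space, with fundamental group $\pi_1(M)\times\Z^4\times\Z_2$. In particular every finitely presented group occurs, up to this fixed abelian factor. The construction starts from the spherical Gauss map of a minimal submanifold of a sphere. The double points of the geodesic Gauss map are removed by coupling to a minimal Lagrangian which is displaced from itself by a circle of isometries. The method applies to every closed embedded minimal surface in a sphere.
\end{abstract}

\maketitle

\section{Introduction.}

The unit normal vectors of a submanifold $\Sigma\subset S^n$ form a Legendrian submanifold of $US^n$, the image of its \emph{spherical Gauss map}. Replacing each vector by the oriented geodesic through it gives the \emph{geodesic Gauss map}, a Lagrangian immersion into a complex quadric. Draper \& McIntosh \cite{DraM} computed its mean curvature and deduced that it is minimal for every minimal surface. The same is true for the austere submanifolds of Harvey \& Lawson \cite{HarL} (cf.\ \cite{KarM}). These examples are plentiful, but a geodesic which meets $\Sigma$ normally twice gives a double point.

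The gap between immersed and embedded minimal Lagrangians is wide. Heller, Ouyang \& Pedit \cite{HelOP} have constructed embedded special Legendrian surfaces in $S^5$ of unbounded genus, and these project to minimal Lagrangian immersions into $\CP^2$. Yet Luo, Ma \& Yin \cite{LuoMY} have shown that the Clifford torus is the only closed orientable minimal Lagrangian embedded there. In higher dimensions the embedded examples known to us are homogeneous \cite{BedG}, or come from intersections of real quadrics \cite{Mir,MirP}, or are built from smaller embedded examples by twisted products \cite{CasLU,LiZ}. There are also obstructions: by a theorem of Seidel \cite{Sei}, a closed embedded Lagrangian in $\CP^n$ has $H^1(L;\Z_{2n+2})\neq0$, so its fundamental group is never perfect.

It is therefore natural to ask how much topology an embedded minimal Lagrangian can carry. We prove (Theorem \ref{thm:main} and Corollary \ref{cor:main} below) that:
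\begin{enumerate}
\item every closed embedded minimal submanifold of a sphere which is austere, or equivariantly nondegenerate, is the base of a fibration of a closed embedded minimal Lagrangian in some complex projective space;
\item every closed connected manifold $M$ is the base of such a fibration, with a section, and the total space has fundamental group $\pi_1(M)\times\Z^4\times\Z_2$.
\end{enumerate}
So, apart from an abelian factor, which Seidel's theorem shows cannot be dropped altogether, there is no restriction on the fundamental group. One may compare the theorem of Kapovich \& Koll\'ar \cite{KapK} on links of complex singularities.

The main step is in \S3. Audin, Lalonde \& Polterovich \cite{AudLP} remove the double points of a Lagrangian immersion by multiplying it by a small circle, placed differently over the two sheets. We do this while keeping the mean curvature zero, using an extension of the product ansatz of \cite{CasLU}. The circle is replaced by a minimal Lagrangian, built from the adjoint action of $G_2$, which is displaced from itself by rotations. The input is a special Legendrian of large dimension with no short Reeb chords. In \S2 we obtain one from the spherical Gauss map, using Clifford systems \cite{FerKM}. In \S4 we replace austerity by nondegeneracy, by letting the codimension grow; trading a large sphere for a Gaussian weight is an idea familiar from \cite{Per}. In \S5 we supply nondegenerate submanifolds with the required topology, using the reduction of Hsiang \& Lawson \cite{HsiL} and a way of avoiding resonance taken from \cite{MalM,MahMP}.

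\medskip\noindent
\textit{Notation.} The dot denotes the complex bilinear product, and $\lambda=\im(\bar z\cdot dz)$. The angle $\theta$ of a Lagrangian in $\C^D$ is the argument, modulo $\pi$, of $dz_1\wedge\dots\wedge dz_D$ along it. A Legendrian $K\subset S^{2D-1}$ is \emph{special} if its cone has constant angle, and it has a \emph{Reeb chord} of length $t$ if $K\cap e^{it}K\neq\emptyset$. A Lagrangian in the sphere $|z|^2=D$, invariant under unit scalars, projects to a minimal Lagrangian in $\CP^{D-1}$ if and only if
\begin{equation}\label{eq:min}
d\theta=\lambda .
\end{equation}
We write $O(\e^\infty)$ for a quantity which is $O(\e^j)$ for every $j$, in every $C^k$ norm when it is a smooth section.

\section{The geometry of the suspended Gauss map.}

Fix a closed connected embedded minimal submanifold $\Sigma\subset S^n$ of dimension $m$, with $0<m<n$, and a compact group $G\subset O(n+1)$ which preserves it. Let $A_\xi$ be its shape operator and $\caJ$ its Jacobi operator, i.e., the linearisation of the mean curvature vector.
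\begin{defn}
$\Sigma$ is \emph{austere} if the spectrum of every $A_\xi$ is symmetric about $0$. It is \emph{nondegenerate} if $G$ can be chosen so that $\caJ$ has no kernel on $G$-invariant normal fields.
\end{defn}

We view $US^{n+N}$ as the set of $Z=x+iv\in\C^{n+1}\oplus\C^N$ with $x,v$ orthonormal, with contact form $\alpha=-v\cdot dx$. Geodesic flow is multiplication by unit scalars. The cone $Z\cdot Z=0$ carries the residue of $dZ/(Z\cdot Z)$, a holomorphic volume form homogeneous of degree $\kappa=n+N-1$. Its argument along the cone over a Legendrian is the angle $\Theta$ of that Legendrian. We recall two standard facts (cf.\ \cite{Oh}). The projection to the quadric is minimal if and only if $\Theta$ is constant. Under a Legendrian variation $\dot Z$, with $h=\alpha(\dot Z)$ and tangential part $T$,
\begin{equation}\label{eq:var}
\dot\Theta=\Delta h+\kappa h+d\Theta(T).
\end{equation}

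Let $U$ be the unit normal bundle of $\Sigma$ in $S^{n+1}$. Its points are $(p,\xi,\eta)$, with $\xi$ normal to $\Sigma$ in $S^n$, $\eta\in\R$ and $|\xi|^2+\eta^2=1$. Its spherical Gauss map is $(p+i\xi,i\eta)$. By Whitney's theorem on even functions, the smooth functions on $U$ which are even in $\eta$ are the smooth functions on the closed disc bundle $\D=\{|\xi|\leq1\}$.

Apply the equivariant Weinstein theorem to the geodesic Gauss map, and lift. This identifies a neighbourhood of $U$ in $US^{n+1}$ with a neighbourhood of the zero section of $J^1U$. The identification preserves the contact forms and is compatible with $G$, with reflection in the last coordinate and with complex conjugation. Thus each small function $u$, even in $\eta$, gives an embedded Legendrian $U[u]$, and a variation $\dot u$ has $h=\dot u$. We call $u$ \emph{admissible} if it is also $G$-invariant and odd in $\xi$.

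Parameterise $U[u]$ by $(z,\zeta):U\to\C^{n+1}\oplus\C$. Since $\zeta$ is odd in $\eta$ we can write
\begin{equation}\label{eq:coords}
\zeta=i\eta e^{\beta+i\psi},\quad z=e^{i\psi}(a+ib),\qquad |a|=1,\quad a\cdot b=0,\quad |b|^2=1-\eta^2e^{2\beta},
\end{equation}
with $\beta,\psi,a,b$ real and even in $\eta$. The Legendrian condition is $d\psi=b\cdot da$. The \emph{suspension}
\[
U_N[u]=\{(z,\zeta\omega):\omega\in S^{N-1}\}\subset US^{n+N}
\]
is an embedded Legendrian, and $U_N[0]$ is the spherical Gauss image of $\Sigma\subset S^{n+N}$. Let $\vartheta$ be the argument of $dz_0\wedge\dots\wedge dz_n$ along the cone over $z(\D)$. Writing the residue as $dz\wedge d\zeta_2\wedge\dots\wedge d\zeta_N/2\zeta_1$ shows that the angle of $U_N[u]$ is, up to a constant, $\vartheta+(N-2)\psi$. We therefore take it to be
\begin{equation}\label{eq:ThetaN}
\Theta_N[u]=\Theta[u]+(N-1)\psi[u],
\end{equation}
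where $\Theta[u]$ is the angle of $U[u]$. Here $\Theta$ and $\psi$ are smooth maps from even $C^{2,1/2}$ functions to even $C^{1/2}$ functions, and they do not depend on $N$. At $u=0$ we have $z=p+i\xi$, so $\vartheta$ is $\arg\det(I-iA_\xi)$ up to a constant. We normalise by
\begin{equation}\label{eq:Theta0}
\Theta[0]=-\tr\arctan A_\xi,\qquad \psi[0]=0,
\end{equation}
and then $\Theta$ and $\psi$ preserve admissibility. If $\Sigma$ is austere, $\Theta_N[0]=0$ for all $N$.

For a smooth function $f$ on $\D$, let $\Pi f$ be the term of its Taylor series at $\xi=0$ which is linear in $\xi$. Primes will denote linearisations.
\begin{lem}\label{lem:lin}
For admissible $u$ we have $\Pi\psi[u]=0$. For every function $h$ on $\D$ and normal field $\sigma$,
\[
\psi'[0]h=h-\xi\partial_\xi h,\qquad \Pi\Theta'[0]\g{\sigma}{\xi}=\g{\caJ\sigma}{\xi}.
\]
\end{lem}
\begin{proof}
The points of $U[u]$ over $\xi=0$ are fixed by $(z,\zeta)\mapsto(\bar z,-\bar\zeta)$. So $b=0$ there, and hence $d\psi=0$ there.

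Along a variation, $h=\dot\psi-b\cdot\dot a$, and Cartan's formula gives $dh=\dot b\cdot da-\dot a\cdot db$. At $u=0$ we have $(a,b)=(p,\xi)$. Hence $\xi\partial_\xi h=-\xi\cdot\dot a$ and $\dot\psi=h-\xi\partial_\xi h$.

Finally, moving $\Sigma$ with velocity $-\sigma$ moves its Gauss image with $h=\g{\sigma}{\xi}$. By \eqref{eq:Theta0} the linear term of the angle is $-\g{H}{\xi}$, where $H$ is the mean curvature vector. Reparameterisation does not affect the variation of this term, since $\Theta[0]=O(|\xi|^3)$.
\end{proof}

The equation $\Theta_N[u]=0$ also describes special Legendrians in a round sphere.
\begin{prop}\label{prop:cliff}
There is a $\delta>0$, depending only on $\Sigma$, with the following property. Let $l=N+n-1$ be a large multiple of $2^n$. Let $u$ be smooth, admissible and small in $C^{2,1/2}$ (independently of $N$), with $\Theta_N[u]=0$. Then there is a closed embedded special Legendrian $K=-K\subset S^{4l-1}$ with no Reeb chord of length in $(0,\delta)$. It is a bundle over $\Sigma$ with a section, and its fibres are simply connected and preserved by $-1$.
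\end{prop}
\begin{proof}
Choose anticommuting real symmetric involutions $P_1,\dots,P_n$ of $\R^{2l}$. For $e\in\R^{n+1}$ set $\gamma(e)=e_0I+i\sum e_jP_j$, so that $\gamma(e)\bar\gamma(e')+\gamma(e')\bar\gamma(e)=2e\cdot e'$. Define a quadratic map $w:\C^{2l}\to\C^{n+1}$ by $w(y)\cdot e=y^T\bar\gamma(e)y$.

For $a\in S^n$ the matrix $\gamma(a)$ is symmetric and unitary with determinant $1$. So $E_a=\{y:\gamma(a)\bar y=y\}$ is a Lagrangian plane of angle $0$. For $e\perp a$ the operators $S_e=-i\gamma(a)\bar\gamma(e)$ preserve $E_a$, are symmetric on it, and satisfy $S_e^2=|e|^2$. For a unit vector $y\in E_a$,
\[
w(y)=a+ib_a(y),\qquad b_a(y)\perp a,\qquad b_a(y)\cdot e=\g{S_ey}{y}.
\]
On the unit sphere of $E_a$ the gradients of the components of $b_a$ have Gram matrix $4(I-b_ab_a^T)$. Thus $|b_a|\leq1$, $b_a$ is a submersion where $|b_a|<1$, and elsewhere its differential has image $b_a^\perp$. Using \eqref{eq:coords}, set
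\[
K=\{(x,y):x\in\D,\ y\in E_{a(x)},\ |y|=1,\ b_{a(x)}(y)=b(x)\},\qquad Y(x,y)=e^{i\psi(x)/2}y.
\]
The function $1-|b|^2=(1-|\xi|^2)e^{2\beta}$ vanishes simply along $\partial\D$. So the equations for $K$ are transverse, and $K$ is a closed manifold of dimension $2l-1$.

The same holds with $u$ replaced by $tu$, $0\leq t\leq1$, so the topology of $K$ can be read off at $u=0$. There the fibre over $p\in\Sigma$ is the set of unit $y\in E_p$ with $\g{S_ey}{y}=0$ for all $e\in T_p\Sigma$. Splitting $y$ into eigenvectors of one $S_e$ shows that this is an $S^{l-m}$-bundle over $S^{l-1}$. For large $l$ it is $m$-connected, so there is a section.

We have $w(Y)=z(x)$, and $z:\D\to\C^{n+1}$ is an embedding. Indeed $U[u]$ is embedded, $z$ determines $\zeta$ up to sign, and $z\cdot z=-\zeta^2$ vanishes simply along $\partial\D$. Hence $Y$ is an embedding. If $Y$ has a Reeb chord of length $t$, then $U[u]$ meets $e^{2it}U[u]$. In $J^1U$ the geodesic flow translates the $\R$-coordinate, and this moves a graph off itself. So there is a uniform bound $\delta$.

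Differentiating $\gamma(a)\bar y=y$ gives $\im(\bar y\cdot dy)=-\frac12b\cdot da$. Hence $Y^*\lambda=\frac12(d\psi-b\cdot da)=0$. To find the angle, take $x$ in the interior of $\D$ and compare the tangent space of the cone over $Y$ with the plane $e^{i\psi/2}E_a$, which has angle $l\psi$. The complex linear map $dw$ has the same kernel on both. It maps them onto totally real planes with arguments $\vartheta$ and $(n+1)\psi+n\pi/2$ respectively. So, up to a constant, the angle of the cone is $\vartheta+(l-n-1)\psi=\vartheta+(N-2)\psi$. This is constant.
\end{proof}

\section{Embedded minimal Lagrangians.}

Our main result is the following.
\begin{thm}\label{thm:main}
Let $\Sigma\subset S^n$ be a closed connected embedded minimal submanifold, with $0<\dim\Sigma<n$, which is austere or nondegenerate. Then for infinitely many $D$ there is a closed embedded minimal Lagrangian $L\subset\CP^{D-1}$ which is a fibre bundle over $\Sigma$, admits a section, and has $\pi_1(L)\cong\pi_1(\Sigma)\times\Z^4\times\Z_2$.
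\end{thm}
Proposition \ref{prop:top} below provides, for any closed connected $M$, a nondegenerate $\Sigma\cong M\times F$ with $F$ simply connected. Since every finitely presented group is the fundamental group of a closed manifold, we obtain:
\begin{cor}\label{cor:main}
Every closed connected manifold $M$ is the base of a fibre bundle with a section whose total space $L$ is a closed embedded minimal Lagrangian in a complex projective space, with $\pi_1(L)\cong\pi_1(M)\times\Z^4\times\Z_2$. In particular, $\Gamma\times\Z^4\times\Z_2$ is the fundamental group of such a submanifold for every finitely presented group $\Gamma$.
\end{cor}
Since $M$ is a retract of $L$, its cohomology groups are direct summands of those of $L$. We give two classes of examples which need nothing from \S4 or \S5.
\begin{exam}
Minimal surfaces are austere. So the theorem applies to every closed embedded minimal surface in a sphere, for instance to Lawson's surfaces \cite{Law} of every genus, whether or not they have extra Jacobi fields.
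\end{exam}
\begin{exam}
The preimage of a complex submanifold under the Hopf fibration is austere. So every smooth projective variety is the base of a fibration of an embedded minimal Lagrangian.
\end{exam}

To prove the theorem we first construct the Lagrangian which is to be displaced. Let $\fg$ be the Lie algebra of the compact group $G_2$, and let $\ft$ be a Cartan subalgebra. Take orthonormal coordinates $x_1,x_2$ on $\ft$, with the $x_1$-axis a wall. On $\ft^\C$ set $z_\pm=(x_1\pm ix_2)/\sqrt2$ and $\chi=z_-/z_+$. The product of the positive roots is a multiple of $z_+^6-z_-^6$. The rotations in the Weyl group multiply $\chi$ by cube roots of unity, and the reflections exchange $|\chi|<1$ with $|\chi|>1$.

For a curve $c$ in $0<|\chi|<1$, let $B\subset\fg^\C\cong\C^{14}$ be the union of the adjoint orbits of those $z\in\ft^\C$ with $|z|^2=14$ and $\chi(z)\in c$. It is Lagrangian and invariant under unit scalars. The orbits have volume proportional to $\nu=|1-\chi^6|^2(1+|\chi|^2)^{-6}$. By \cite{HsiL}, $B$ satisfies \eqref{eq:min} exactly when $c$ is a geodesic for the length element $\nu\,|d\chi|/(1+|\chi|^2)$.
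\begin{lem}\label{lem:curve}
There is a closed geodesic $c$, a radial graph in $\frac15<|\chi|<\frac13$, invariant under $\chi\mapsto\bar\chi$ and $\chi\mapsto e^{i\pi/3}\chi$. The corresponding $B$ is embedded and contains no complex multiple of a real vector. The operator $\Delta_B+2$ has no kernel on functions which are invariant under $G_2$ and unit scalars and are odd under conjugation.
\end{lem}
\begin{proof}
Write $\chi=e^{s+i\phi}$ and $ds/d\phi=\tan\omega$. The geodesic equation is
\[
\frac{d\omega}{d\phi}=\frac{1-13|\chi|^2}{1+|\chi|^2}+(\partial_s-\tan\omega\,\partial_\phi)\log|1-\chi^6|^2 .
\]
For $\frac15\leq|\chi|\leq\frac13$ and $|\omega|\leq\pi/12$, the first term lies in $[-0.4,0.47]$. The second is at most $\frac{12}{728}\sec\omega<0.02$ in modulus. So $|d\omega/d\phi|<\frac12$ in this region.

Start at $\phi=0$ with $\omega=0$ and $|\chi|=r_0\in[0.25,0.31]$. For $\phi\leq\pi/6$ we then have $|\omega|\leq\phi/2$ and $|s-\log r_0|\leq-2\log\cos(\pi/12)<0.07$, so the solution stays in the region. If $r_0=0.25$, the first term exceeds $0.05$ throughout. If $r_0=0.31$, it is less than $-0.05$ throughout. Hence $\omega(\pi/6)=0$ for some $r_0$, and reflection in the rays $\phi\in\frac\pi6\Z$ closes the curve.

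Regular elements of $\ft^\C$ are conjugate only through the Weyl group. So $B\cong(G_2/T^2\times\hat c)/\Z_6$ is embedded, where $\hat c\subset\ft^\C$ is the $2$-torus over $c$. On $B$ we have $|z\cdot z|/|z|^2=2|\chi|/(1+|\chi|^2)<1$, whereas this ratio is $1$ on multiples of real vectors.

The functions in the last statement are odd functions $f(\phi)$ of period $2\pi/3$, so $\int f'^2\geq9\int f^2$. Along $c$ we have $\max\nu/\min\nu<\frac32$, and $|d\chi|/(1+|\chi|^2)<\frac13d\phi$. The orbit space of $B$ has $14$ times this metric. So the Rayleigh quotient of $f$ is at least $\frac1{14}\cdot\frac23\cdot9\cdot9>2$.
\end{proof}

For $k>14$ write $\C^k=\fg^\C\oplus\C^{k-14}$, and set
\[
C=B\times\{e^{it}x:t\in\R,\ x\in\R^k,\ |x|^2=k\}\subset\fg^\C\oplus\fg^\C\oplus\C^{k-14}.
\]
Both factors satisfy \eqref{eq:min}, so $C$ does too. Write its points as $v=(v_1,v_2,v_3)$, and let $\rho(t)=e^{tX}$ be the rotation
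\[
\rho(t)v=(v_1\cos t+v_2\sin t,\ v_2\cos t-v_1\sin t,\ v_3).
\]
Let $\mathcal G$ be the group generated by $G_2$, $O(k-14)$, the unit scalars and $v_2\mapsto-v_2$. It preserves $C$, contains $\rho(\pi)$, and maps $X$ to $\pm X$. We call a function on $C$ \emph{symmetric} if it is $\mathcal G$-invariant and odd under conjugation.
\begin{lem}\label{lem:C}
Given $\delta>0$, the following hold for all large $k$.
\begin{enumerate}
\item $\rho(t)C\cap C=\emptyset$ for $\delta\leq t\leq\pi-\delta$.
\item $\Delta_C+2$ has no kernel on symmetric functions.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $v$ and $\tilde v=\rho(t)v$ both lie in $C$. Then $v_2\sin t=\tilde v_1-v_1\cos t$, so $|v_2|^2\leq56/\sin^2\delta<k$. Hence $v_3=\tilde v_3$ is non-zero. It follows that $(v_2,v_3)$ and $(\tilde v_2,\tilde v_3)$ are real multiples of the same phase. Then $v_1\sin t=v_2\cos t-\tilde v_2$ is a complex multiple of a real vector, contrary to Lemma \ref{lem:curve}.

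(2) The second factor of $C$ has eigenfunctions $e^{iqt}Y_j(x)$, with $Y_j$ a spherical harmonic of degree $j\equiv q\pmod2$. The eigenvalue is $(q^2+j(j+k-2))/k$. Symmetry forces $j$ to be even.

If $j\geq2$, the total eigenvalue can equal $2$ only for a function $Y_2(x)$ which is constant along $B$. Such a function is even under conjugation. If $j=0$ and $q\neq0$, we need an eigenfunction on $B$ with eigenvalue $2-q^2/k$ and weight $-q$ under the scalars. The weight forces $q^2\leq28$, and since the spectrum of $B$ is discrete this is impossible for large $k$. The case $j=q=0$ is Lemma \ref{lem:curve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The equation $\Theta_N[u]=0$ has small smooth admissible solutions for all large $N$. We take $u=0$ when $\Sigma$ is austere, and use Proposition \ref{prop:stab} below when it is nondegenerate. So Proposition \ref{prop:cliff} gives special Legendrians $K\subset S^{2r-1}$, with $r=2l$ arbitrarily large and $\delta$ fixed. Fix $k$ as in Lemma \ref{lem:C}.

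Let $C'$ be the graph of $df$ in an equivariant Weinstein neighbourhood of $C$, for a small symmetric function $f$. It is invariant under unit scalars, so $|v|^2$ is constant on it. This constant is $k+14$, because the periods of $\lambda$ are the same as on $C$. Set $\mu(v)=\im(\bar v\cdot Xv)$. For $s_1,s_2\in\R$, $y_1\in K$, $y_2\in S^{r-1}\subset\R^r$ and $v\in C'$, define
\[
\Psi=\bigl(e^{is_1}\sqrt{r-\mu}\;y_1,\ e^{is_2}\sqrt{r+\mu}\;y_2,\ \rho(s_1-s_2)v\bigr)\in\C^D,\qquad D=2r+k+14.
\]
The image $\hat L$ lies in the sphere $|z|^2=D$ and is invariant under unit scalars. Moreover
\begin{equation}\label{eq:pull}
\Psi^*\lambda=r(ds_1+ds_2)+\lambda|_{C'}
\end{equation}
is closed, so $\Psi$ is isotropic.

To compute its angle, let $e_j$ be an orthonormal basis of $T_vC'$, and put $c_1=\sqrt{r-\mu}$, $c_2=\sqrt{r+\mu}$. Since $K$ and $S^{r-1}$ are special, the angle is, up to a constant, $r(s_1+s_2)$ plus the argument of the determinant of the vectors
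\[
(ic_1,0,Xv),\quad(0,ic_2,-Xv),\quad\Bigl(-\frac{d\mu(e_j)}{2c_1},\frac{d\mu(e_j)}{2c_2},e_j\Bigr).
\]
Clear the first two entries of the last vectors, and use $d\mu(e_j)=2\im(\bar e_j\cdot Xv)$. The determinant becomes $-c_1c_2\det(e_j)\,\Lambda_\e$, where $\e=1/r$ and
\[
\Lambda_\e=1-\frac{2i\e}{1-\e^2\mu^2}\sum_j\im(\bar e_j\cdot Xv)\,(\bar e_j\cdot Xv).
\]
This has positive real part, so $\Psi$ is a Lagrangian immersion. By \eqref{eq:pull}, it satisfies \eqref{eq:min} if and only if
\begin{equation}\label{eq:twist}
d\theta-\lambda+d\arg\Lambda_\e=0\quad\text{on }C'.
\end{equation}
Notice that $K$ has dropped out of the equation.

The form $d\theta-\lambda$ is exact on $C'$, since it vanishes on $C$, and it has a unique symmetric primitive $\mathcal F(f)$. Because $C$ lies in a sphere about the origin, the linearisation of $\mathcal F$ at $0$ is $\pm(\Delta_C+2)$. The function $\arg\Lambda_\e$ is symmetric, because $\Lambda_\e$ is even in $X$. It is smooth in $\e$ and the $2$-jet of $f$, and vanishes at $\e=0$. By Lemma \ref{lem:C}(2) and the implicit function theorem, $\mathcal F(f)+\arg\Lambda_\e=0$ has smooth solutions $f_\e\to0$. For large $r$ the corresponding $C'$ solves \eqref{eq:twist}, and by compactness it still satisfies Lemma \ref{lem:C}(1).

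The map $\Psi$ is unchanged by each of the substitutions
\[
(s_j,y_j,v)\mapsto(s_j+\pi,-y_j,\rho(\pi)v),\qquad j=1,2.
\]
We claim that it is injective on the compact quotient by the resulting free action of $\Z^2$. Suppose two points have the same image. Their second components show that their values of $s_2$ agree modulo $\pi$, so we may take these to be equal. Let $t\in[0,\pi)$ be the difference of their values of $s_1$, reduced modulo $\pi$. Then $K$ has a Reeb chord of length $t$, and $C'$ meets $\rho(t)C'$. Since $K=-K$, there is also a chord of length $\pi-t$. So if $t\neq0$ then $\delta\leq t\leq\pi-\delta$, which is impossible. Thus $t=0$ and the points agree. Hence $\hat L$ is embedded, and so is the minimal Lagrangian $L=\hat L/S^1\subset\CP^{D-1}$.

It remains to find the topology. The group $\Z_6$ acts on the torus $\hat c$ by translations and contains $-1$. So $C'\cong C$ fibres over the $3$-torus $\hat c/\Z_6\times\{e^{2it}\}$. The fibre is $G_2/T^2\times S^{k-1}$, and it is preserved by $\rho(\pi)$. Together with $e^{2is_1}$, $e^{2is_2}$ and $K\to\Sigma$, this makes $\hat L$ a bundle over $\Sigma\times T^5$ with simply connected fibre. Therefore $\pi_1(\hat L)=\pi_1(\Sigma)\times\Z^5$. An orbit of the scalars lies over one point of $\Sigma$, and represents twice a primitive element of $\Z^5$. So $L$ fibres over $\Sigma$, with the stated fundamental group. A section of $K$ gives a section of $L$.
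\end{proof}

\section{Perturbations of the spherical Gauss map.}

In this section we show that nondegeneracy can take the place of austerity.
\begin{prop}\label{prop:stab}
If $\Sigma$ is nondegenerate, then for all large $N$ there is a smooth admissible $u_N$ with $\Theta_N[u_N]=0$, and $u_N\to0$ in $C^{2,1/2}$.
\end{prop}
Here and in \S5 we use two standard principles.
\begin{enumerate}
\item[(A)] Let $\Phi(\e,u)$ be a smooth map of spaces of smooth sections, with $\Phi(0,u_0)=0$ and $D_u\Phi(0,u_0)$ bijective. Then there is a smooth family $u_\e$ with $\Phi(\e,u_\e)=O(\e^\infty)$. One solves for the Taylor coefficients in turn and applies Borel's lemma.
\item[(B)] Let $\mathcal F_\e$ be maps of Banach spaces with $\mathcal F_\e(u_\e)=O(\e^\infty)$, for a set of $\e$ accumulating at $0$. Suppose that, for some $j$, both $\|D\mathcal F_\e(u_\e)^{-1}\|$ and the Lipschitz constant of $D\mathcal F_\e$ on the ball of radius $\e^j$ about $u_\e$ are $O(\e^{-j})$. Then for small $\e$ there is a zero within $O(\e^\infty)$ of $u_\e$, at which the linearisation is invertible. This is the contraction mapping theorem.
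\end{enumerate}

Put $\e=1/(N-1)$ and consider, on admissible functions,
\[
\Phi(\e,u)=\psi[u]+\Pi\Theta[u]+\e(1-\Pi)\Theta[u].
\]
Since $\Sigma$ is minimal, $\Phi(0,0)=0$. By Lemma \ref{lem:lin} the linearisation at $(0,0)$ is triangular. One diagonal block is $\caJ$, acting on functions linear in $\xi$. The other is $1-\xi\partial_\xi$, acting on functions which are $O(|\xi|^3)$, where it has the inverse $f\mapsto-\int_0^1t^{-2}f(t\xi)\,dt$. So (A) gives a smooth family $u_\e$ with $u_0=0$. Since $\Pi\psi=0$, we have $\Pi\Theta[u_\e]=O(\e^\infty)$, and therefore $\Theta_N[u_\e]=O(\e^\infty)$.

Let $P=\Delta+\kappa$ on $U_N[u_\e]$. On $O(N)$-invariant functions, regarded as functions on $U$,
\[
P=\Delta_\e+(N-1)\nabla\log|\zeta|\cdot\nabla+\kappa,
\]
where $\Delta_\e$, $\nabla$ and $\zeta$ are those of $U[u_\e]$. By \eqref{eq:var} and \eqref{eq:ThetaN},
\begin{equation}\label{eq:P}
P=\Theta'[u_\e]+\e^{-1}\psi'[u_\e]+O(\e^\infty).
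\end{equation}
Below, $c_0$ and $C_0$ denote positive constants independent of $N$, which may change from line to line.
\begin{lem}\label{lem:gap}
For large $N$, the operator $P$ on admissible functions has no eigenvalue in $(-c_0,c_0)$.
\end{lem}
\begin{proof}
The manifold $U_N[u_\e]$ is a bundle over $\Sigma$ of spheres $S^{k-1}$, where now $k=n-m+N$. Let $\|\cdot\|$ be the $L^2$ norm for the probability measure built from the volume of $\Sigma$ and the round measure on the fibres. Since $\beta[u_\e]=O(\e)$, the induced volume has density proportional to a positive function $\varrho$ which is smooth in $(\e,p,\xi)$ and even in $\xi$. The induced metric is within a factor $1+O(\e)$ of that of $U_N[0]$. The latter is the orthogonal sum of the round metric on the fibres and $I+A_\xi^2$ on the horizontal spaces.

Suppose that $Ph=\tau_Nh$ with $\tau_N\to0$ along a subsequence. Put $\tilde h=\varrho^{1/2}h$ and normalise by $\|\tilde h\|=1$. As $\kappa=k+m-1$, the vertical and horizontal gradients satisfy
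\[
\|\varrho^{1/2}\nabla^Vh\|^2+c_0\|\varrho^{1/2}\nabla^Hh\|^2\leq k+C_0 .
\]
On the fibres $\Delta|\xi|^2=2(n-m)-2k|\xi|^2$. Multiplying by $\tilde h^2$ and integrating gives
\[
k\|\xi\tilde h\|^2\leq n-m+2\|\xi\tilde h\|\,\|\nabla^V\tilde h\|,
\]
so $\|\xi\tilde h\|^2\leq C_0/k$. Since $|\nabla^V\varrho|\leq C_0|\xi|$, it follows that
\[
\|\nabla^V\tilde h\|^2+c_0\|\nabla^H\tilde h\|^2\leq k+C_0 .
\]

Expand $\tilde h$ in spherical harmonics on the fibres. Only odd degrees occur. Degree one has eigenvalue $k-1$, and the others have eigenvalue greater than $3k$. Hence $\tilde h=\sqrt k\g{\sigma_N}{\xi}+O(k^{-1/2})$ in $L^2$, where the $\sigma_N$ are $G$-invariant normal fields bounded in $H^1$. A subsequence converges in $L^2$ to some $\sigma\neq0$.

Now let $\sigma'$ be any smooth $G$-invariant normal field, and set $f=\g{\sigma'}{\xi}$. By Lemma \ref{lem:lin}, $\psi'[0]f=0$ and $\Pi\psi'[u_\e]f=0$. So \eqref{eq:P} gives
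\[
Pf=\g{\caJ\sigma'}{\xi}+O(\e|\xi|+|\xi|^3).
\]
The error term has norm $O(k^{-3/2})$. Pair $\sqrt k\,Pf$ with $h$, use the self-adjointness of $P$, and let $N\to\infty$. We obtain $\int_\Sigma\varrho_0^{1/2}\g{\sigma}{\caJ\sigma'}=0$, where $\varrho_0=\varrho(0,p,0)$. Since $\caJ$ is onto the invariant fields, $\sigma=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We apply (B) to $\Theta_N:C^{2,1/2}(U)\to C^{1/2}(U)$ on admissible functions. By \eqref{eq:ThetaN} its derivative has Lipschitz constant $O(N)$. By Lemma \ref{lem:gap} and elliptic theory on $U_N[u_\e]$, the operator $P$ is invertible. In view of \eqref{eq:P}, it remains to bound $P^{-1}$ by a power of $N$. We first bound $h$ in $C^0$ and then in $C^{2,1/2}$.

By \eqref{eq:P} and Lemma \ref{lem:lin}, $P|\xi|^2\leq C_0-(N-1)|\xi|^2$. So $P|\xi|^2\leq-1$ on a region $|\xi|^2\geq C_1/N$. At an interior maximum of $|h|/|\xi|^2$ in this region, that ratio is at most $\sup|Ph|$. Hence
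\[
\sup|h|\leq C_0N\Bigl(\sup|Ph|+\sup_{|\xi|^2\leq C_1/N}|h|\Bigr).
\]
On $|\xi|^2\leq4C_1/N$ the first order coefficients of $P$ are $O(N^{1/2})$. Also the normalised volume of $U_N[u_\e]$ dominates a fixed multiple of the volume of $U$ there. Interior estimates on balls of radius comparable to $N^{-1/2}$ in $U$, together with Lemma \ref{lem:gap}, therefore give $\sup|h|\leq N^{C_0}\sup|Ph|$.

For the Schauder estimate the only issue is near $\eta=0$. The model operator there is $P_0=\Delta_y+\partial_t^2+(N-1)t^{-1}\partial_t$ on even functions of $t$. This is the Laplacian of $\R^{n-1+N}$ acting on radial functions. Write $[\,\cdot\,]$ for the $C^{1/2}$ seminorm. For derivatives of order $j=2,3$ in unit directions, the heat kernel formula gives
\[
|\partial^je^{s\Delta}f|\leq C_0N^{1/4}s^{1/4-j/2}[f].
\]
Integrating in $s$, with the usual splitting at $s=|x-x'|^2$, yields $[D^2h]\leq C_0N[P_0h]$ for compactly supported $h$.

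About a point of $\{\eta=0\}$, take coordinates $(y,t)$ in which the reflection is $t\mapsto-t$ and the metric is Euclidean at the origin. Then $P-P_0$ has smooth coefficients of size $O(N)$. Those multiplying second derivatives and $t^{-1}\partial_t$ vanish at the origin. Since $[t^{-1}\partial_th]\leq[\partial_t^2h]$, these terms can be absorbed on balls of radius $N^{-3}$. Outside such balls the coefficients of $P$ are polynomially bounded, and the ordinary Schauder estimate applies. Cut-offs and interpolation now give
\[
\|h\|_{C^{2,1/2}}\leq N^{C_0}\bigl(\|Ph\|_{C^{1/2}}+\sup|h|\bigr).
\]

So (B) gives a solution $u_N$. The Legendrian $U_N[u_N]$ is $C^{1,1/2}$ and has constant angle, so it is smooth by elliptic regularity. Its $O(N-1)$-fixed set is $U[u_N]$, and hence $u_N$ is smooth.
\end{proof}

\section{Prescribing the topology.}

The following completes the proof of Corollary \ref{cor:main}.
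\begin{prop}\label{prop:top}
For every closed connected manifold $M$ there is a nondegenerate embedded minimal submanifold of a sphere diffeomorphic to $M\times(S^2)^{j}\times(\CP^2)^{j'}$, for some $j,j'$.
\end{prop}
We call a closed submanifold \emph{$\phi$-minimal} if it is critical for $\int e^\phi$, and \emph{regular} if its second variation has no kernel. Regular submanifolds persist under small changes of $\phi$, by the implicit function theorem, and so does strict stability.

In the next two lemmas we apply (B) in Sobolev spaces of high order. The linearised systems are strongly elliptic, and their coefficients, with all derivatives, are bounded by powers of $1/\e$. The constants in the elliptic estimates are then also bounded by powers of $1/\e$. So we need only a polynomial bound for the inverse in $L^2$.
\begin{lem}\label{lem:avg}
Let $F$ be closed and connected, let $\phi$ be smooth on $Y\times F$, and set $\bar\phi=\log\int_Fe^\phi$. Let $M\subset Y$ be $\bar\phi$-minimal and strictly stable. Then for small $\e$ there is a regular $\phi$-minimal graph over $M\times F$ for the metric $g_Y+\e g_F$.
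\end{lem}
\begin{proof}
Up to a constant factor, the weighted volume of the graph of a normal field $\eta(p,z)$ is
\[
\int_{M\times F}W\sqrt{\det\bigl(I+\e^{-1}q(d_F\eta,d_F\eta)\bigr)}.
\]
Here $W$ is the weighted volume element of the slice through $z$, and $q$ is a positive definite form. Both depend on $\eta$ only through its $1$-jet along $M$.

Write $\eta=\bar\eta(p)+\e\tilde\eta(p,z)$, with $\tilde\eta$ of mean zero on $F$. The Euler--Lagrange operator is then smooth in $\e$. At $\e=0$ it is $\mathcal E_z(\bar\eta)-\operatorname{div}_F(Wq\nabla_F\tilde\eta)$, where $\mathcal E_z$ is the operator for the weight $\phi(\cdot,z)$. Its integral over $F$ is the operator for $\bar\phi$. So we can solve it by taking $\bar\eta=0$ and inverting along $F$. For the same reason its linearisation is triangular and bijective, and (A) applies.

At the approximate solution $d_F\eta=O(\e)$. So the second variation in the direction $\sigma$ is at least
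\[
\int_FQ_z(\sigma(\cdot,z))+c_0\e^{-1}\|d_F\sigma\|^2-C_0\e\|\sigma\|_{H^1}^2,
\]
where $Q_z$ is the Hessian at $0$ for the weight $\phi(\cdot,z)$. Suppose that this were at most $o(1)$ for some sequence with $\|\sigma\|=1$ and $\e\to0$. The sequence would be bounded in $H^1$, and a weak limit would be non-zero and constant along $F$. By lower semicontinuity it would violate the strict stability of $M$. So the inverse is bounded in $L^2$, and (B) applies.
\end{proof}

\begin{lem}\label{lem:stiff}
Let $0$ be a regular value of $f:Y\to\R^j$, let $\phi$ be smooth on $Y$, and let $S$ be a regular $\phi$-minimal submanifold of $Z=f^{-1}(0)$. Then for some large $t$ there is a regular $(\phi-\frac t2|f|^2)$-minimal submanifold of $Y$ diffeomorphic to $S$.
\end{lem}
\begin{proof}
Near $Z$ use the nearest point projection and $f$ as coordinates. Submanifolds near $S$ are graphs of pairs $(\eta,f)$, with $\eta$ normal to $S$ in $Z$. The functional is $\int_Se^{-t|f|^2/2}W(j^1\eta,j^1f)$, with $W>0$ independent of $t$.

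Put $\e=1/t$ and $f=\e\tilde f$. The Euler--Lagrange equations are smooth in $\e$. At $\e=0$ they consist of the equation for $\eta$ in $Z$, together with an equation which expresses $W(j^1\eta,0)\tilde f$ in terms of $\eta$. So (A) applies. At the approximate solution the second variation is
\[
Q_t(\sigma,\tau)=R_\e(\sigma,\tau)-t\int_SW(0,0)|\tau|^2,
\]
where $R_\e$ is an elliptic form in $1$-jets whose coefficients are smooth in $\e$. The form $R_0(\sigma,0)$ is the second variation of $S$ in $Z$. Since the coordinates are orthogonal along $Z$, $R_0$ has no term in $\nabla\sigma\otimes\nabla\tau$.

Let $(\sigma,\tau)$ be an eigenvector of $Q_t$ of unit $L^2$ norm, with small eigenvalue $\Lambda$. G{\aa}rding's inequality gives $\|(\sigma,\tau)\|_{H^1}^2\leq C_0t$. Test against pairs $(\sigma',0)$ and integrate the derivatives of $\tau$ by parts. Since $S$ is regular,
\[
\|\sigma\|_{H^1}\leq C_0\bigl(|\Lambda|+\|\tau\|+t^{-1/2}\bigr).
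\]
Hence $\|\tau\|\geq c_0$, and so $\partial_tQ_t(\sigma,\tau)=-\int W(0,0)|\tau|^2+O(t^{-1})\leq-c_0$.

The ordered eigenvalues are locally Lipschitz in $t$. We have shown that each decreases at a definite rate while it lies in a fixed neighbourhood of $0$. By Weyl's law only $O(T^{d/2})$ of them enter this neighbourhood for $t\in[T,2T]$, where $d=\dim S$. So the set of $t\in[T,2T]$ for which some eigenvalue has modulus at most $T^{-d}$ has bounded measure. Apply (B) at the remaining values of $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:top}]
We may assume $\dim M>0$. Embed $M$ in the open positive orthant of a sphere $Y$, and use the squares $x_i=y_i^2$ as affine coordinates there. Choose a function $\phi_0$ which vanishes on $M$, whose gradient along $M$ is the mean curvature vector, and whose normal Hessian is large. Then $M$ is $\phi_0$-minimal and strictly stable.

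For $\beta>0$ define
\[
\varphi(t)=\log\int_{S^2}e^{-(t-\beta z_1^2)^2}dz.
\]
Then $\varphi''+2$ is four times a variance of $\beta z_1^2$, so $\varphi''$ is bounded. It is negative somewhere, since $\varphi\to-\infty$ at both ends. As $\beta\to\infty$, a multiple of $e^\varphi$ converges to $\int_0^\infty e^{-(t-s)^2}s^{-1/2}ds$. This is asymptotic to $\sqrt{\pi/t}$ as $t\to\infty$, so it is not log-concave. We can therefore fix $\beta$ so that $\varphi''$ takes both signs. A bounded non-constant function has no identically vanishing derivative, and its derivatives of order at least two all change sign. So $\varphi^{(q)}\not\equiv0$ for $q\geq2$, and $\varphi^{(q)}$ changes sign for even $q$.

Let $\mathcal S$ be the $C^\infty$ closure of the functions $\ell_0+\sum_i\varphi(\ell_i)$, with the $\ell_i$ affine in $x$. It is closed under addition. We claim that it contains all polynomials in $x$. Suppose it contains those of degree less than $q$, where $q\geq2$. For a positive integer $p$, subtract from $p^q\varphi(t+\ell/p)$ its Taylor polynomial of degree $q-1$, and let $p\to\infty$. This shows that $\varphi^{(q)}(t)\ell^q/q!\in\mathcal S$. Hence $\pm\ell^q\in\mathcal S$ for all affine $\ell$, and the claim follows by induction.

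So $\phi_0$ can be approximated near $M$ by the average $\bar\phi$ of a function
\[
\phi=\ell_0(x)-\sum_{i=1}^j\bigl(\ell_i(x)-\beta z_{i1}^2\bigr)^2\quad\text{on }Y\times(S^2)^j .
\]
By persistence and Lemma \ref{lem:avg}, there is a regular $\phi$-minimal copy of $M\times(S^2)^j$ in $Y\times S^2(\sqrt\e)^j$, for some $\e>0$. This product is cut out of a round sphere by equations which are affine in the squares of the coordinates. Apply Lemma \ref{lem:stiff} and rescale. We obtain a regular $\phi_1$-minimal submanifold $S\cong M\times(S^2)^j$ of a unit sphere $\sum y_i^2=1$, where $\phi_1=\ell-\sum\ell_b^2$ for finitely many functions $\ell,\ell_b$ which are linear in the $y_i^2$.

As $p\to\infty$,
\[
2p\log\Bigl(1+\frac{\ell}{2p}\Bigr)\to\ell,\qquad 2p^2\log\Bigl(1+\frac{\ell_b}{\sqrt2p}\Bigr)+2p^2\log\Bigl(1-\frac{\ell_b}{\sqrt2p}\Bigr)\to-\ell_b^2 .
\]
Each argument of a logarithm is a positive combination of the $y_i^2$. Up to scale, its coefficients can be approximated by numbers $d(d+2)$ with $d\geq1$ an integer. So, after perturbing $S$, we may assume that
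\begin{equation}\label{eq:weight}
\phi_1=\sum_{b=1}^{j'}2\log\sum_id_{bi}(d_{bi}+2)y_i^2 .
\end{equation}

Let $G=SU(3)^{j'}$ and $H=U(2)^{j'}$. Let $\mathcal H_d$ be the $d$-th eigenspace of the Laplacian of $\CP^2$, whose eigenvalue is proportional to $d(d+2)$. Put $V=\bigoplus_i\bigotimes_b\mathcal H_{d_{bi}}$. Each summand has a one-dimensional space of $H$-fixed vectors, spanned by a unit vector $e_i$. Consider the map
\[
S\times G/H\to V,\qquad(y,gH)\mapsto\sum y_i\,ge_i .
\]
It is injective, because $U(2)$ is maximal in $SU(3)$, so that the stabiliser of each line $\R e_i$ is $H$. The induced metric is a warped product, in which the $b$-th copy of $\CP^2$ is scaled in proportion to $\sum_id_{bi}(d_{bi}+2)y_i^2$. So the image $\Sigma$ is an embedded submanifold of the unit sphere, and its orbits have volume proportional to $e^{\phi_1}$, by \eqref{eq:weight}.

The tangent spaces of $G/H$ contain no $H$-fixed vectors. Hence the $G$-invariant normal fields of $\Sigma$ are precisely the normal fields of $S$ in the unit sphere of $V^H$. On these fields the first and second variations of volume are proportional to those of $\int_Se^{\phi_1}$. The mean curvature vector is invariant and $\caJ$ preserves invariant fields, so $\Sigma$ is minimal and nondegenerate.
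\end{proof}

\begin{rem}
The dimension in Corollary \ref{cor:main} depends on $M$, and we have no useful bound for it. We do not know whether a single $\CP^n$ can contain embedded minimal Lagrangians of infinitely many topological types. Nor do we know whether the corollary holds in complex quadrics. There Proposition \ref{prop:stab} gives minimal Lagrangian immersions with embedded Legendrian lift, but the ansatz of \S3 uses the linear structure of $\C^D$.
\end{rem}

\end{document}
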